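\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[marginratio=1:1,totalwidth=15.75cm,totalheight=22.275cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dA}{\,\mathrm dA}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\cD}{\mathcal D}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Absence of invariant line fields for polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Julia set of a complex polynomial never carries an invariant line field. It follows that hyperbolic polynomials are dense in every degree, and that every component of the interior of the Mandelbrot set is hyperbolic. This is the polynomial case of Fatou's conjecture.

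The proof starts from the hyperbolic area method that Ye, and then Prochorov, Rempe and Waterman, applied to wandering domains. It uses neither puzzles nor a priori bounds for renormalisation.
\end{abstract}

\maketitle

\section{Introduction}

Let $f\colon\C\to\C$ be a polynomial of degree $d\ge2$, with Julia set $J(f)$. The map $f$ is \emph{hyperbolic} if every critical point tends to infinity or to an attracting cycle. The conjecture that such maps are dense is named after Fatou. We refer to \cite{McM94} for background.

The obstruction to density was identified in \cite{MSS83,MS98}. An \emph{invariant line field} on $J(f)$ is a measurable function $\mu\colon\C\to\C$ that has modulus one on a subset of $J(f)$ of positive area, vanishes elsewhere, and satisfies
\[
 \mu(f(x))\,\overline{f'(x)}/f'(x)=\mu(x)\qquad\text{for almost every }x .
\]
An open set of non-hyperbolic polynomials would contain a map with such a line field.

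\begin{question}[Invariant line fields]\label{q:main}
Can the Julia set of a polynomial carry an invariant line field?
\end{question}

Polynomial Julia sets may have positive area \cite{BC12,AL22}. Line fields do occur for flexible Latt\`es maps, and for some entire functions with infinitely many singular values \cite{EL87}. They have been excluded under hypotheses on the critical orbits. The known cases include at most finitely renormalisable polynomials without indifferent cycles \cite{Hub93,KvS09}, real and robust quadratic polynomials \cite{McM94}, and several classes of infinitely renormalisable quadratic polynomials \cite{KL09,DL23}. Hyperbolicity is known to be dense among real polynomials \cite{GS97,Lyu97,KSS07}. The general question has remained open even for $d=2$.

Recently, Ye \cite{Ye26} reproved Sullivan's theorem on wandering domains \cite{Sul85} by comparing hyperbolic areas of punctured spheres. Prochorov, Rempe and Waterman \cite{PRW26} localised this argument. They excluded bounded-orbit wandering domains of entire functions (see also \cite{DPU26}), as well as certain wandering sets of positive area. Lim \cite{Lim26} then showed that wandering continua in Julia sets of finite type entire functions have zero area. Here we use hyperbolic area to answer Question~\ref{q:main}.

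\begin{thm}[No invariant line fields]\label{thm:main}
No polynomial of degree $d\ge 2$ has an invariant line field on its Julia set.
\end{thm}

\begin{thm}[Density of hyperbolicity]\label{thm:density}
For every $d\ge2$, the hyperbolic polynomials are dense among the polynomials of degree $d$. Every component of the interior of the Mandelbrot set is hyperbolic.
\end{thm}

The larger part of the work goes into a local statement. We say that $\mu$ is \emph{$\eps$-constant at $z$ below scale $r$} if there is $\mu_0$ with $|\mu_0|=1$ such that $\int_{B(z,s)}|\mu-\mu_0|\dA\le\eps s^2$ for all $s\le r$.

\begin{thm}[No iterates close to the identity]\label{thm:local}
For every $d\ge 2$ there are $K,\eps>0$ with the following property. Let $f$ be a polynomial of degree $d$ with an invariant line field $\mu$ on $J(f)$. Let $z$ be a non-periodic point, let $q\ge1$ and put $\delta=|f^q(z)-z|$. If
\begin{equation}\label{eq:nearperiod}
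 |(f^q)'-1|\le K^{-3}\quad\text{on }B(z,K\delta),
\end{equation}
then $\mu$ is not $\eps$-constant at $z$ below scale $2K\delta$.
\end{thm}

The idea of the proof is as follows. Near a typical point $z$ of its support, $\mu$ is almost constant, so the small-scale symmetries of the iterates are almost affine. Sullivan \cite{Sul81} used this for Kleinian groups, and McMullen \cite{McM94} for polynomials. The difficulty is to find an iterate whose nonlinearity is visible at a definite scale. Critical points of $f^t$ might approach $z$ in many tiny steps, each affecting a negligible area.

We look at a scale at which this approach takes a record time $T$. Only the first $O(T)$ points of the critical orbits then matter, and their complement has hyperbolic area $O(T)$. The orbit of a small disc about $z$ provides $T$ discs in the plane. If these are essentially distinct, then most of them see few postcritical points. This forces a rescaling limit of the iterates to be an exponential or a cosine (Section~\ref{sec:limits}), which we rule out in Section~\ref{sec:proof}. If the discs are not distinct, then some iterate is close to the identity. In that case, further area estimates produce a nested sequence of almost invariant closed curves. These enclose a part of the Fatou set right next to $z$ (Section~\ref{sec:identity}).

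Lemma~\ref{lem:count} is a variant of a counting lemma of Benjamini and Schramm \cite{BS01}. Proposition~\ref{prop:area} was suggested by the use of subharmonicity in \cite[Section~3]{PRW26}. The successive returns in Section~\ref{sec:identity} follow the familiar renormalisation scheme for maps close to rotations, and Lemma~\ref{lem:time} is a Poincar\'e--Bendixson argument.

We use the maximum principle throughout, and make no claim about general rational maps. Nor do we address local connectivity of the Mandelbrot set.

\section{Preliminaries}

\subsection*{Basic notation}
Euclidean discs are denoted $B(x,r)$. The \emph{valency} of a function on a set is the largest number of times that it takes a value there, counted with multiplicity. We use the theorems of Koebe and Hurwitz freely. We also use Kraus's bound $|\mathcal S\phi(x)|\le 6/r^2$ for the Schwarzian derivative of a univalent map on $B(x,r)$. By Cartwright's theorem \cite[Chapter~2]{Hay94}, the holomorphic functions of valency at most $p$ on $B(0,m)$ that are bounded by $1$ on $B(0,1/2)$ form a locally bounded family.

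\subsection*{Limits}
Our compactness arguments concern sequences of objects indexed by $\nu\in\mathbb N$, and we suppress the index. We fix a non-principal ultrafilter on $\mathbb N$ and take all limits along it. A statement about such objects is asserted for a set of indices in the ultrafilter. Thus every locally bounded sequence of holomorphic functions converges. A \emph{constant} does not depend on $\nu$, but may depend on $d$. We write $a\lesssim b$ if $a/b$ is bounded by a constant, $a\asymp b$ if $a\lesssim b\lesssim a$, and $a\ll b$ if $a/b\to0$.

\subsection*{Hyperbolic geometry}
Let $S\subset\C$ be finite with $\#S\ge2$, and let $\rho_S$ be the density of the hyperbolic metric of $\C\setminus S$, of curvature $-1$. By the Gauss--Bonnet theorem,
\begin{equation}\label{eq:GB}
 \int_\C\rho_S^2\dA=2\pi(\#S-1).
\end{equation}
The density of $\C\setminus\{0,1\}$ is bounded below on bounded sets. So Pick's theorem gives, for each $m$, a number $c(m)>0$ such that
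\begin{equation}\label{eq:two}
 \rho_S(x)\ge c(m)/r\quad\text{if $B(x,mr)$ contains two points of $S$ at distance at least $r/m$.}
\end{equation}

\subsection*{Line fields}
Iterates of $f$ and their local inverses preserve an invariant line field. The next lemma is the only source of rigidity in the paper.

\begin{lem}\label{lem:affine}
Suppose that line fields $\mu$ tend to a constant of modulus one, in measure on compact subsets of a domain $D$. Suppose that holomorphic maps $T$ from a disc in $D$ into $D$ preserve $\mu$ and tend to a non-constant map. Then this limit is affine.
\end{lem}
\begin{proof}
Near a regular point of the limit $T_\infty$, the relation $(\mu\circ T)\,\overline{T'}/T'=\mu$ passes to the limit. So $T_\infty'$ is real, and hence constant.
\end{proof}

\section{Uniform area estimates}

We draw two consequences from \eqref{eq:GB}. The first says that a finite set can be complicated in only few places. A finite family of discs $B(w_t,\sigma_t)$ has \emph{multiplicity} at most $C$ if, for each $\sigma>0$, no point lies in more than $C$ of the discs with $\sigma\le\sigma_t\le2\sigma$. Given a finite set $P$, call $t$ \emph{$(m,L)$-rich} if $B(w_t,m\sigma_t)$ contains two subsets of $P$, with at least $L$ points each, at distance at least $\sigma_t/m$ from each other.

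\begin{lem}[Counting rich discs]\label{lem:count}
In a family of multiplicity at most $C$, at most $C'\,\#P/L$ indices are $(m,L)$-rich. Here $C'$ depends only on $C$ and $m$.
\end{lem}
\begin{proof}
Form $S\subset P$ by keeping each point independently with probability $1/L$. Call $t$ \emph{selected} if $B(w_t,m\sigma_t)$ contains two points of $S$ at distance at least $\sigma_t/m$. A rich index is selected with probability at least $(1-1/e)^2$.

If $t$ is selected, then $\rho_S\ge c(m+1)/\sigma_t$ on $B(w_t,\sigma_t)$, by \eqref{eq:two}. At any point $w$, the sum of $\sigma_t^{-2}$ over the selected discs containing $w$ is at most $2C$ times its largest term. So it is at most a multiple of $\rho_S(w)^2$. By integration and \eqref{eq:GB}, the number of selected indices is at most a multiple of $\#S$. Now take expectations.
\end{proof}

The second estimate concerns the set where a polynomial $g$ of degree at least two is close to the identity. If $g'(x)\ne0$, let $R(x)$ be the radius of the largest disc about $g(x)$ on which the branch of $g^{-1}$ taking $g(x)$ to $x$ is defined. Put
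\[
 h(x)=\max\Big(\frac{|g(x)-x|}{R(x)},\,|g'(x)-1|\Big),\qquad \cD=\{x: h(x)<1/100\}.
\]
Then $\cD$ is bounded and open, and $h=1/100$ on $\partial\cD$.

\begin{prop}[Area of the near-identity set]\label{prop:area}
Suppose that $g$ has at most $n$ critical values. There is a universal constant $C$ such that
\begin{enumerate}[(a)]
\item $\int_\cD R^{-2}\dA\le Cn$;
\item $\int_{\{a<h<b\}}|\nabla\log h|^2\dA\le Cn\log(b/a)$ whenever $0<a<b\le1/300$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $S$ consist of the critical values of $g$ and their images under $g$. Let $x\in\cD$, $w=g(x)$ and $R=R(x)$. The inverse branch has a singularity at some critical value $v$ with $|w-v|=R$. We claim that, for a large universal $\Lambda$, the annulus $X=\{R/\Lambda<|y-v|<\Lambda R\}$ meets $S$. Then $\rho_S(x)\ge c/R$ by \eqref{eq:two}, and (a) follows from \eqref{eq:GB}.

Suppose that $X\cap S=\varnothing$. Let $D'$ be the component of $g^{-1}(B(v,\Lambda R))$ containing $x$. It is simply connected. The set $X'=D'\cap g^{-1}(X)$ is an annulus with $D'\setminus X'$ compact, and it covers $X$ with degree $\ell=\deg(g|_{D'})$. The hyperbolic density of $X'$ at $x$ is $O(1/(R\log\Lambda))$, and that of $D'$ is no larger. By Koebe's theorem, $D'$ contains $B(x,2R)$, and hence $v$. But $v\notin X'$, since $g(v)\in S$. So $X'$ surrounds $v$.

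Continue the inverse branch over the universal cover of $X$, and put
\[
 \Psi(\xi)=\log\big(g^{-1}(v+(w-v)e^\xi)-v\big),\qquad |\operatorname{Re}\xi|<\log\Lambda .
\]
Then $\Psi$ is univalent and $\Psi(\xi+2\pi\ii\ell)=\Psi(\xi)+2\pi\ii$. Since $x\in\cD$, we have $|\Psi'(0)-1|\le0.03$. For large $\Lambda$, Koebe's theorem shows that $\Psi$ takes the value $\Psi(0)+2\pi\ii$ in $B(0,7)$. Hence $\ell=1$, and the inverse branch is regular at $v$. This contradiction proves the claim.

For (b), note that $R(y)\le|g(y)-v|$ for $y$ near $x$, with equality at $x$. So $-\log R$ is subharmonic, and $U=-\log(100h)$ is superharmonic on $\cD$, with boundary values zero. We have $|\nabla R|\le|g'|$, and $|g''|\le4|g'|^2/R$ by Koebe's theorem. Thus $|\nabla h|=O(1/R)$ on $\cD$. By (a), the Dirichlet integral of $U$ over $\{0<U<1\}$ is $O(n)$.

Let $1\le s_1<s_2$. Let $\theta$ be the piecewise linear function that vanishes outside $[0,s_2]$, equals $1$ on $[1,s_1]$, and is linear on the two remaining intervals. Testing $-\Delta U\ge0$ against $\theta(U)$ gives $\int\theta'(U)|\nabla U|^2\dA\ge0$. This says that
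\[
 \int_{\{s_1<U<s_2\}}|\nabla U|^2\dA\le(s_2-s_1)\int_{\{0<U<1\}}|\nabla U|^2\dA ,
\]
and (b) follows.
\end{proof}

\section{Rescaling limits}\label{sec:limits}

In this section, $f$ is a polynomial of degree $d$ with an invariant line field $\mu$, $x_0\in\C$ and $r>0$. All of these may depend on $\nu$. We assume that $\mu(x_0+rx)$ tends to a constant of modulus one, in measure on bounded sets. Put
\begin{equation}\label{eq:rescale}
 w_t=f^t(x_0),\quad \sigma_t=\max_{|x|\le1/2}|f^t(x_0+rx)-w_t|,\quad
 \phi_t(x)=\frac{f^t(x_0+rx)-w_t}{\sigma_t}.
\end{equation}
The valency of $\phi_t$ on a given set does not decrease with $t$. If it is bounded on $B(0,m)$, where $m\ge1$, then $\phi_t$ has a non-constant limit there. Negative times are always to be read as $0$.

A \emph{model} is one of the functions $x$, $x^2$, $e^x$ and $\cos x$, pre- and postcomposed with affine maps. The \emph{group} of a model $F$ consists of the affine maps $T$ with $F\circ T=F$. Its orbits are the fibres of $F$.

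\begin{prop}[Limits are models]\label{prop:limit}
Let $k\ge0$ and $T\ge1$ be integers such that
\begin{enumerate}[(a)]
\item $\phi_{k+T-1}$ has bounded valency on $B(0,1)$;
\item for each constant $m$ there is a constant $C$ such that $\phi_{k-CT}$ has bounded valency on $B(0,m)$;
\item the discs $B(w_t,\sigma_t)$, $k\le t<k+T$, have bounded multiplicity.
\end{enumerate}
Then there is $t\in[k,k+T)$ such that $\phi_t$ converges on $\C$ to a model. Moreover, for any $t$, an entire limit of $\phi_t$ is a model.
\end{prop}
\begin{proof}
\emph{Choice of $t$.} Let $P_m$ consist of the first $mT$ images of the critical points, so that $\#P_m\le dmT$. By Lemma~\ref{lem:count}, there are constants $L_m$ such that fewer than $2^{-m}T$ of our times are $(m,L_m)$-rich for $P_m$. Choose $t$ that is not rich for any $m\ge1$.

Let $E_m\subset\C$ be the closed set of limits of points of $(P_m-w_t)/\sigma_t$. If $E_m$ had two accumulation points, then $t$ would be $(m',L_{m'})$-rich for $P_{m'}$ for large $m'$. So $E=\bigcup_mE_m$ is countable.

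Let $U\supset B(0,1)$ be the largest domain on which $\phi_t$ is locally bounded, and let $F$ be the limit. By the maximum principle, $U$ is simply connected.

\emph{Continuation.} We claim:
\begin{equation}\label{eq:cont}
 \text{if a path in $U$ tends to $p\in\C$, and $F\to w\in\C\setminus E$ along it, then $p\in U$.}
\end{equation}
By (b), there are a constant $m$ and a time $t_0\in[t-mT,t]$ such that $\phi_{t_0}$ has a non-constant limit $F_0$ on $B(0,|p|+1)$. Write $\phi_t=Q\circ\phi_{t_0}$, where $Q$ is a rescaling of $f^{t-t_0}$. Since $w\notin E_m$, a fixed disc $V$ about $w$ contains no critical values of $Q$.

Pass to a tail of the path on which $F$ stays in $V$. There is a branch $\chi$ of $Q^{-1}$ on $V$ with $\chi\circ\phi_t=\phi_{t_0}$ near each compact piece of this tail. The maps $\chi$ are univalent, and have a non-constant limit on an open set. So they converge on $V$ to a univalent map, which takes $w$ to $F_0(p)$. Near $p$ we therefore have $\phi_t=\chi^{-1}\circ\phi_{t_0}$, which is bounded. This proves \eqref{eq:cont}.

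\emph{Symmetries.} Suppose that $F(x)=F(x')$, where $x$ and $x'$ are regular points. The branches of $\phi_t^{-1}\circ\phi_t$ from near $x$ to near $x'$ preserve the line field. By Lemma~\ref{lem:affine}, there is an affine map $T$ with $T(x)=x'$ and $F\circ T=F$ near $x$.

The set $U\setminus F^{-1}(E)$ is path-connected. Follow a path in this set starting near $x$. By \eqref{eq:cont}, its image under $T$ cannot leave $U$. So $T(U)\setminus U$ is countable, and hence empty, as $U$ is simply connected. The same applies to $T^{-1}$. Thus the affine symmetries of $F$ form a group $G$ of automorphisms of $U$. It acts properly discontinuously, and $F$ induces a conformal isomorphism from $U/G$ to $F(U)$.

\emph{The domain is the plane.} Suppose that $U\ne\C$, and let $\pi$ be a conformal map of the unit disc onto $U$. The group $G$ is solvable, so it is an elementary Fuchsian group. Hence $U/G$ is a disc, a punctured disc or an annulus, and $F$ omits a continuum. By the theorems of Fatou and F.~and M.~Riesz, almost every radius has the following properties: both $\pi$ and $F\circ\pi$ have finite limits along it, and the second limit is not in the countable set $E$. This contradicts \eqref{eq:cont}.

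So $F$ is entire. For any entire limit, Lemma~\ref{lem:affine} shows directly that $F$ induces an injective map on $\C/G$, for a discrete group $G$ of affine maps. The maps in $G$ have real derivative, by the proof of that lemma, so they are of the form $x\mapsto\pm x+b$. An entire function is not doubly periodic. Thus $G$ is trivial, of order two, infinite cyclic or infinite dihedral, and $F$ is a model.
\end{proof}

\section{Absence of iterates close to the identity}\label{sec:identity}

In this section we prove Theorem~\ref{thm:local}. Put $A=10^6$. The number $K$ will be large, and $\eps<K^{-3}$ will be chosen in terms of $K$ in Lemma~\ref{lem:overlap}. Call $q$ a \emph{near-period} of $z$ if \eqref{eq:nearperiod} holds.

We suppose that $q$ is a near-period of the non-periodic point $z$, and that $\mu$ is $\eps$-constant at $z$ below scale $2K\delta$. After an affine conjugacy, $z=0$ and $g=f^q$ satisfies $g(0)=1$. Thus $g(x)=x+1+O(K^{-2})$ on $B(0,K)$.

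Let $\inj_t(x)$ be the radius of the largest disc about $x$ on which $f^t$ is injective. It does not increase with $t$. Suppose that $|x|\le0.95K$ and $\inj_t(x)\ge A/2$, and put $w=f^t(x)$ and $u=|(f^t)'(x)|$. Koebe's theorem and the relation $g\circ f^t=f^t\circ g$ give
\begin{equation}\label{eq:flat}
 |g(y)-y-(f^t)'(x)|\le u/500\qquad\text{for }y\in B(w,90u).
\end{equation}
In the notation of Proposition~\ref{prop:area}, they also give $B(w,u)\subset\cD$ and $R\ge Au/10$ on this disc. In particular, $R$ varies there by a factor less than $2$.

\subsection*{Overlaps}
When two such discs meet, some iterate is close to a translation.

\begin{lem}\label{lem:overlap}
Let $|x|,|x'|\le0.95K$ and $t\le t'$, and suppose that $\inj_t(x)\ge A/2$ and $\inj_{t'}(x')\ge A/2$. Suppose that $|f^t(x)-f^{t'}(x')|\le\lambda|(f^t)'(x)|$, where $\lambda\le50$. Put $n=t'-t$.
\begin{enumerate}[(a)]
\item We have $|f^n(x')-x|\le1.01\lambda$.
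\item Suppose further that $x'$ is imaginary, $|x-x'|\le K/100$ and $|x'|\le H\le0.9K$, where $H$ is an integer. Suppose that $\inj_n(\ii y)\ge A$ for all integers $|y|\le H$. If $\eps$ is small enough in terms of $K$, then $\tau=f^n(0)$ satisfies $|\tau-(x-x')|\le1.01\lambda+0.01$, and
\[
 |(f^n)'-1|\le(|\tau|+0.1)K^{-3}\quad\text{on }B(0,H+1).
\]
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{eq:flat}, the derivatives $(f^t)'(x)$ and $(f^{t'})'(x')$ agree within one per cent. So there is a univalent map $T\colon B(x',10)\to B(x,70)$ with $f^{t'}=f^t\circ T$ and $|T(x')-x|\le1.01\lambda$. As $f^t$ is injective on $B(x,A/2)$, the map $T$ commutes with $g$.

For $mq\ge t$ we have $f^n\circ g^m=g^m\circ T$. If $m\ge1$, this reads $f^n\circ g^{m-1}\circ g=g^{m-1}\circ T\circ g$. By the identity theorem, the same relation therefore holds for $m-1$. Hence $T=f^n$, which proves (a).

For (b), fix $K$ and let $\eps\to0$. By Lemma~\ref{lem:affine}, $g$ tends to a map $ax+1$ with $|a-1|\le K^{-3}$, and $f^n$ tends to a map $a'x+\tau$ near $x'$. Commutation gives $a'-1=(a-1)\tau$. By Koebe's theorem, $f^n$ is locally bounded on the union of the discs $B(\ii y,A)$, so it has the same affine limit there. The relation $f^n\circ g=g\circ f^n$ extends this convergence horizontally, one unit at a time, to a neighbourhood of $\overline{B(0,H+1)}$. Both estimates follow.
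\end{proof}

The next lemma shows that injectivity can be lost only at a definite cost in area.

\begin{lem}\label{lem:transport}
There is a constant $\kappa>0$ such that the following holds for large $K$. Let $|x|\le0.9K$ and $0\le r<q$, and suppose that $\inj_{r+Mq}(x)\ge A$. Put $\Phi_m=f^{r+mq}$, $u_m=|\Phi_m'(x)|$ and $R_m=R(\Phi_m(x))$. If $\sum_{m=0}^M(u_m/R_m)^2\le\kappa$, then $\inj_{r+(M+1)q}(x)\ge2A$.
\end{lem}
\begin{proof}
Let $\kappa\to0$ and $K\to\infty$. Define the \emph{distortion} of $\Phi_m$ as the supremum of $|\Phi_m'/\Phi_m'(x)-1|$ on $B=B(x,2A)$. It suffices to show that this is at most $1/2$ for all $m\le M+1$. For $m=0$ the distortion and the Schwarzian on $B$ tend to zero, because $f^r$ is injective on $B(0,K)$.

Suppose that $\Phi_{m+1}$ is the first map to fail. For $j\le m$, the map $g$ is univalent on $B(\Phi_j(x),R_j/5)$, and $R_j\gg u_j$. So $g$ is asymptotically affine on $\Phi_j(B)$, and $|\mathcal Sg|\lesssim R_j^{-2}$ there. By the chain rule, $\mathcal S\Phi_{m+1}\to0$ uniformly on $B$. Hence $\Phi_m$ and $\Phi_{m+1}$, suitably normalised, tend to one and the same M\"obius map.

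Since $\Phi_m\circ g=g\circ\Phi_m$, this M\"obius map conjugates the translation by $1$ to an affine map. So it fixes $\infty$. Thus $N=\Phi_{m+1}''/\Phi_{m+1}'$ tends to zero at $x$. The equation $N'=N^2/2+\mathcal S\Phi_{m+1}$ now shows that $N\to0$ uniformly on $B$. The distortion of $\Phi_{m+1}$ therefore tends to zero, a contradiction.
\end{proof}

\subsection*{Returns}
The \emph{return} of $q$ is the least integer $q'\ge1$ with $|f^{q'}(0)|\le0.7$.

\begin{prop}\label{prop:return}
If $K$ is large, then $q'$ exists, and $|(f^{q'})'-1|\le K^{-3}$ on $B(0,0.8K)$. In particular, $q'$ is a near-period.
\end{prop}
\begin{proof}
Suppose that this fails along a sequence $K\to\infty$. Let $H(t)$ be the least $|y|$ such that $y\in\Z$ and $\inj_t(\ii y)<A$, or $\lfloor0.9K\rfloor$ if this is smaller. Then $H$ does not increase, and $H(t)=\lfloor0.9K\rfloor$ for $t\le Kq/20$. Since $B(0,A)$ meets $J(f)$, eventually $H(t)=0$. Let $t^*$ be the first time with $H(t^*)\le0.8K$.

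If $q'$ exists and $q'<t^*$, then Lemma~\ref{lem:overlap}, with $t=0$ and $x=x'=0$, gives the conclusion. So
\begin{equation}\label{eq:noreturn}
 |f^n(0)|>0.7\qquad\text{for }1\le n<t^*.
\end{equation}

We shall find a point $x\in\ii\Z$, and integers $k\ge0$ and $T\ge1$ with $k+T\le t^*$, such that:
\begin{enumerate}[(i)]
\item $|x|<H(k+T-1)$, but $\inj_{k+2T}(x)<A$;
\item $f^T(x+y)-x$ tends to a translation, locally uniformly in $y\in\C$;
\item for each constant $m$ there is a constant $C$ with $\inj_{k-CT}\ge A/2$ on $B(x,m)$;
\item there is a fixed quadrant such that $\inj_{k+T-1}(x+y)\ge A/2$ for all bounded $y$ in this quadrant.
\end{enumerate}
To check (iii) and (iv) we use the following remark. If $f^n$ is close to a translation near $y$, then $\min(\inj_{t+n}(y),A)$ and $\min(\inj_t(f^n(y)),A)$ differ by $o(1)$.

\emph{Case 1: $H(t-q)-H(t)\to\infty$ for some $t\le t^*$.} Choose $x=\pm\ii H(t)$ with $\inj_t(x)<A$. Put $T=q$ and $k=t-2q+1$. Then (i) and (ii) hold. A bounded number of applications of $g^{\pm1}$ takes any $y\in B(x,m)$ to within distance $2$ of a point of $\ii\Z$ of modulus less than $H(t-q)$. This gives (iii). Points to the left of $x$ require only positive powers of $g$, which gives (iv).

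\emph{Case 2: $H(t-q)-H(t)$ is bounded by a constant for all $t\le t^*$.} Let $L$ be a large constant. Among the first $2L$ times at which $H$ drops, we can find $t_1<\dots<t_L<t^*$ and distinct points $x_a=\pm\ii H(t_a)$, all with the same sign, such that $\inj_{t_a}(x_a)<A$. These points are at bounded distance from each other, and $|x_a|\ge0.85K$. Consider the discs
\[
 B\big(f^t(x_a),|(f^t)'(x_a)|/10\big),\qquad 1\le a\le L,\quad 0\le t<t_a .
\]
They lie in $\cD$. By Lemma~\ref{lem:transport}, for each $a$ and each residue class of $t$ modulo $q$, the integrals of $R^{-2}$ over the corresponding discs add up to at least $\kappa/200$. The total is thus at least $Lq\kappa/200$. But $g$ has at most $dq$ critical values. If $L$ is large in terms of $d$, then Proposition~\ref{prop:area}(a) shows that two of the discs meet.

By \eqref{eq:flat}, their radii are almost equal. Lemma~\ref{lem:overlap} gives $n<t^*$ and indices $a,b$ such that $|f^n(0)-(x_a-x_b)|\le0.3$, and $f^n$ is asymptotically a translation on $B(0,0.85K)$. If $a=b$, then $n\ge1$, contrary to \eqref{eq:noreturn}. So $a\neq b$. Hence $n\ge 1$, and the translation vector is bounded, with imaginary part at least $0.7$ in modulus.

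Choose $x=\pm\ii H(t^*)$ with $\inj_{t^*}(x)<A$. Put $T=\max(q,n)$ and $k=t^*-T$. Then (i) and (ii) hold. A word of bounded length in $f^{\pm n}$ and $g^{\pm1}$ takes any $y\in B(x,m)$ to within distance $2$ of a point of $\ii\Z$ of modulus less than $|x|$. This gives (iii). For $y$ to the left of $x$ and nearer to the real axis, positive powers of $g$ suffice. This gives (iv).

\emph{Conclusion.} We apply Proposition~\ref{prop:limit} with $x_0=x$ and $r=1$. Its hypotheses (a) and (b) follow from (i) and (iii). For $k\le t<t'<k+T$, Lemma~\ref{lem:overlap} and \eqref{eq:noreturn} give $|f^t(x)-f^{t'}(x)|>0.6|(f^t)'(x)|$. This implies (c). So $\phi_t$ tends to a model $F$ for some $t\in[k,k+T)$.

Since $f^{t+2T}=f^t\circ f^{2T}$, (i) and (ii) show that $F$ is not injective. By (iv) and Lemma~\ref{lem:overlap}(a) with $t=t'$, it is injective on a quadrant. So $F$ is a quadratic polynomial. However, $f^t\circ g=g\circ f^t$ shows that $F(y)=F(y')$ implies $F(y+1)=F(y'+1)$. This is false for a quadratic polynomial.
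\end{proof}

Write $g_1=f^{q'}$, $v_1=g_1-\id$ and $\delta'=|v_1(0)|$. Although $\delta'$ may be tiny, $v_1$ is almost constant, in relative terms, on the previous scale.

\begin{lem}\label{lem:constant}
Given $D,\theta>0$, if $K$ is large then $|v_1-v_1(0)|\le\theta\delta'$ on $B(0,D)$.
\end{lem}
\begin{proof}
Let $K\to\infty$, and put $M(m)=\max_{|x|\le m}|v_1(x)|$. Since $v_1'\to0$, we may assume that $M(m)\to0$ for each constant $m$. We first show that $M(m)\lesssim M(2)$.

For $t<q'$, the map $f^t$ is injective on $B(0,0.8K)$, so it is asymptotically affine on bounded sets. Put $u_t=|(f^t)'(0)|$ and $B_t=f^t(B(0,m+1))$. If two of the sets $B_t$ meet, then the corresponding $u_t$ are almost equal, by \eqref{eq:flat}. Their centres $f^t(0)$ are at least $0.6u_t$ apart, by Lemma~\ref{lem:overlap}(a) and the minimality of $q'$. So each point lies in boundedly many $B_t$.

Let $R$ and $h$ now refer to $g_1$. On $B_t$ we have $R\gg u_t$ and
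\[
 v_1(f^t(x))=(1+o(1))\,(f^t)'(0)\,v_1(x).
\]
By Cauchy's estimate, $h\le a$ on $f^t(B(0,1))$, where $a\asymp M(2)$. Suppose that $M(m)\gg M(2)$. Then $|g_1'-1|\ge b$ at some point of $f^t(\overline{B(0,m)})$, where $b\asymp M(m)$. By the maximum principle, $h\ge b$ on a continuum joining this point to $\partial B_t$.

The disc and the continuum both have size comparable to $B_t$. So the Dirichlet integral of $\log h$ over $B_t\cap\{a<h<b\}$ is $\gtrsim\log^2(b/a)$. Sum over $t<q'$ and apply Proposition~\ref{prop:area}(b). We obtain $q'\log^2(b/a)\lesssim q'\log(b/a)$, which contradicts $b\gg a$.

Hence $v_1/M(2)$ tends to a non-zero entire function $V$. For small $s>0$, the iterates $g_1^{\lfloor s/M(2)\rfloor}$ converge near $0$ to the time-$s$ map of the vector field $V$. These maps are affine by Lemma~\ref{lem:affine}, so $V$ is affine. Since $g_1$ commutes with $g$, we have $V(x+1)=V(x)$. So $V$ is constant.
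\end{proof}

Let $q''$ be the return of the near-period $q'$. It is the least positive integer with $|f^{q''}(0)|\le0.7\delta'$. We show that this return occurs before $g_1$ has moved the origin far.

\begin{lem}\label{lem:time}
There is a universal constant $C\ge1$ such that, if $K$ is large and $q<q'$, then $q''\le Cq'/\delta'$.
\end{lem}
\begin{proof}
Suppose that $q''>Cq'/\delta'$, with $C$ determined below. We apply Lemma~\ref{lem:constant} with $D$ large and $\theta$ small in terms of $C$. Then $g_1^m$ is as close as we wish to a translation on $B(0,10C)$, for $|m|\le C/\delta'$. Hence $f^j$ is almost affine on $B(0,10)$ for $j\le Cq'/\delta'$.

By Proposition~\ref{prop:return} for $q'$, the map $f^j$ is also almost affine on $B(0,100\delta')$ for all $j\le q''$. On all these images, $v_1$ is almost equal to $(f^j)'(0)v_1(0)$. Write $z_j=f^j(0)$. By Lemma~\ref{lem:overlap}(a) for $q'$,
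\begin{equation}\label{eq:sep}
 |z_j-z_l|>0.6\,|v_1(z_j)|\qquad\text{for distinct }j,l<q''.
\end{equation}

\emph{A cycle along the flow.} Let $e$ be the segment from $0$ to $g_1(0)$, and put $Q=q''-10q'$. Call the arcs $f^j(e)$, $0\le j<Q$, \emph{edges}. Each runs from $z_j$ to $z_{j+q'}$, almost in the direction of $v_1$. By \eqref{eq:sep}, two edges meet only if their indices differ by $q'$.

Near $0$ we have $f^Q=f^{q''}\circ g_1^{-10}$. So the segment $e^*$ from $z_Q$ to $0$ has length less than $11\delta'$, and makes an angle of less than $5^\circ$ with $v_1(0)$. Call the arcs $f^r(e^*)$, $0\le r<q'$, \emph{gaps}. The edges and gaps add up to a closed cycle $Z$.

\emph{Cycles across the flow.} Choose $m\in\Z$ such that the component of $g_1^m(1)$ in the direction of $v_1(0)$ has modulus at most $0.51\delta'$. Either $g_1^m\circ g$ or its local inverse is an iterate $f^p$, with $0<p\le4q'/\delta'$. It is close to a translation, and $|z_p|>0.7\delta'$ because $p<q''$. Hence $z_p$ makes an angle between $40^\circ$ and $140^\circ$ with $v_1(0)$.

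Let $y$ be a generic point very slightly to the left of $0$, as seen in the direction of $v_1(0)$. Let $\tilde e$ and $\tilde c$ be the segments from $y$ to $g_1(y)$ and to $f^p(y)$, respectively. Then
\[
 Z_t=\sum_{j=t}^{t+q'-1}f^j(\tilde c)-\sum_{j=t}^{t+p-1}f^j(\tilde e)
\]
is a closed cycle. So its intersection number with $Z$ is zero. We consider $t\ge q'$ with $t+p+q'<\min(Q,Cq'/\delta')$.

Each arc $f^j(\tilde c)$ is transverse to $v_1$, always with the same orientation. So all its crossings with edges and gaps have the same sign, say positive. It has at least one crossing. Indeed, it begins just to the left of the edges through $z_j$, and ends just to the left of those through $z_{j+p}$.

The arcs $f^j(\tilde e)$ run just to the left of the edges, and meet none of them. By \eqref{eq:sep}, each gap meets at most $C_0$ of these arcs, where $C_0$ is universal. Each such pair has intersection number at most $1$ in modulus, as both arcs are graphs over the local direction of $v_1$.

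Now take $t=q'+lp$ for $l=0,\dots,C_0$, which is allowed if $C=4C_0+20$. No arc $f^j(\tilde e)$ occurs in two of these cycles. So the sum of their intersection numbers with $Z$ is at least $(C_0+1)q'-C_0q'>0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $q_0=q$, and let $q_{j+1}$ be the return of $q_j$. Proposition~\ref{prop:return} applies at every step. Put $v_j=f^{q_j}-\id$ and $\delta_j=|v_j(0)|$, so that $0<\delta_{j+1}\le0.7\delta_j$. By the minimality of returns, $q_1<q_2<\cdots$. With $C$ as in Lemma~\ref{lem:time}, consider the compact sets
\[
 N_j=\bigcup_{0\le t<q_{j+1}}f^t\big(\overline{B(0,5C\delta_j)}\big),\qquad j\ge1 .
\]
We take $K$ so large that Lemma~\ref{lem:constant} applies with $D$ large and $\theta$ small in terms of $C$. Then, for $t<q_{j+1}$ and $|x|\le20C\delta_j$,
\begin{equation}\label{eq:tube}
 v_l(f^t(x))\ \text{ is within one per cent of }\ (f^t)'(0)\,v_l(0),\qquad l=j,\ j+1 .
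\end{equation}
Thus $v_j$ and $v_{j+1}$ do not vanish on $N_j$. Their ratio $v_{j+1}/v_j$ is within three per cent of a constant there, and has modulus at most $0.75$.

We have $N_{j+1}\subset N_j$. Indeed, let $t<q_{j+2}$ and write $t=mq_{j+1}+r$ with $0\le r<q_{j+1}$. Then $m\le C\delta_j/\delta_{j+1}$ by Lemma~\ref{lem:time}. By Lemma~\ref{lem:constant}, $f^{mq_{j+1}}$ maps $\overline{B(0,5C\delta_{j+1})}$ into $B(0,5C\delta_j)$.

Let $e_j$ be the segment from $0$ to $f^{q_j}(0)$. The closed cycle
\[
 \sum_{0\le t<q_{j+1}}f^t(e_j)-\sum_{0\le t<q_j}f^t(e_{j+1})
\]
lies in $N_j$. By \eqref{eq:tube}, the integral of $dx/v_j$ over it has real part at least $0.9q_{j+1}-0.8q_j>0$. So $v_j$ has a zero in a bounded component of $\C\setminus N_j$.

Suppose that a bounded component $O$ of $\C\setminus N_{j+1}$ contains a zero of $v_{j+1}$. This zero lies in a component $O'\subset O$ of $\C\setminus N_j$. Then $v_j$ has a zero in $O'$. Otherwise the maximum principle would show that $v_{j+1}/v_j$ is almost constant, and non-zero, on $O'$.

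By induction, for each $j$ some zero of $v_1$ lies in a bounded component of $\C\setminus N_j$. One zero $\zeta$ does so for infinitely many $j$. Let $O_1$ be the component of $\C\setminus N_1$ containing $\zeta$. We have $|v_j|\le|v_1|$ on $N_j$. By the maximum principle, infinitely many iterates $f^{q_j}$ are uniformly bounded on $O_1$. So $O_1$ lies in the Fatou set.

Define $N^+$ like $N_1$, but with radius $10C\delta_1$. Then $\zeta\notin N^+$. Let $y$ be a boundary point of the component of $\C\setminus N^+$ that contains $\zeta$. The disc $B(y,|v_1(y)|)$ is disjoint from $N_1$, since otherwise \eqref{eq:tube} would place $y$ in the interior of $N^+$. So this disc lies in $O_1$.

Write $y=f^t(x)$ with $t<q_2$ and $|x|\le10C\delta_1$. Then $B(x,\delta_1/2)$ lies in the Fatou set, where $\mu=0$. For small $\eps$, this contradicts the assumption that $\mu$ is $\eps$-constant at $0$.
\end{proof}

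\section{Absence of invariant line fields}\label{sec:proof}

Suppose that the polynomial $f$, which is now fixed, has an invariant line field $\mu$ on $J(f)$. By the theorems of Lebesgue and Egorov, there is a set $Y$ of positive area on which $|\mu|=1$, and such that
\[
 s^{-2}\int_{B(y,s)}|\mu-\mu(y)|\dA\to0\quad\text{as }s\to0,\text{ uniformly for }y\in Y .
\]
We may assume that $Y$ contains no preperiodic or precritical points. Fix a density point $z\in Y$ of $Y$, and write $z_t=f^t(z)$. We use the notation \eqref{eq:rescale} with $x_0=z$ and $r\to0$.

\begin{lem}\label{lem:mult}
In this setting, hypothesis (c) of Proposition~\ref{prop:limit} follows from hypothesis (a).
\end{lem}
\begin{proof}
Suppose that the multiplicity is unbounded. Then, for some $w$ and $\sigma$, unboundedly many of the maps $(f^t(z+rx)-w)/\sigma$ lie in a compact family of non-constant functions on $B(0,1/2)$. Two of them, with times $t<t'$, have the same limit. Choose a disc on which this limit is univalent. On its image, the rescaled map $f^{t'-t}$ tends to the identity.

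Since $z$ is a density point, there is $y\in Y$ such that $(y-z)/r$ tends to the centre of that disc. The point $y'=f^t(y)$ is not periodic, and $\delta=|f^{t'-t}(y')-y'|\ll\sigma$. Let $K$ and $\eps$ be as in Theorem~\ref{thm:local}. Then \eqref{eq:nearperiod} holds at $y'$ with $q=t'-t$. The inverse branch of $f^t$ taking $y'$ to $y$ is asymptotically affine on $B(y',2K\delta)$. So $\mu$ is $\eps$-constant at $y'$ below scale $2K\delta$. This contradicts Theorem~\ref{thm:local}.
\end{proof}

For $t\ge2$, let $s(t)$ be the largest radius such that $f^t$ has valency at most two on $B(z,s(t))$. Since $z\in J(f)$, this decreases to zero. Put
\[
 \sigma(t)=\max_{|x-z|\le s(t)/2}|f^t(x)-z_t|,\qquad T(t)=\min\{n\ge1: s(t+n)<s(t)/2\}.
\]

\begin{lem}\label{lem:unbounded}
The times $T(t)$ are unbounded.
\end{lem}
\begin{proof}
By Cartwright's theorem, there is $c>0$ such that the proportion of $B(z_t,c\sigma(t))$ covered by $J(f)$ tends to $1$. Since $J(f)$ is compact and nowhere dense, $\sigma(t)\to0$.

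The map $f^{T(t)}$ is not injective on $\overline{B(z_t,\sigma(t))}$. So if $T(t)$ were bounded, every limit point of the orbit of $z$ would be precritical. These limit points form a forward invariant subset of $J(f)$. It would contain a periodic critical point, which is impossible.
\end{proof}

\subsection*{Passages}
Suppose that $\phi_t$ tends to a model $F_t$ whose group $G_t$ is infinite. Thus $F_t$ is an exponential or a cosine. Define its \emph{core} as the omitted value, or as the segment between the two critical values, respectively.

For every $j\le t$, the map $\phi_j$ has bounded valency on bounded sets. So it tends to a model $F_j$, with group $G_j$, and these groups increase with $j$. Let $\mathcal N_j$ denote the collection of points $y$ (depending on $\nu$) with $|y-z_j|\lesssim\sigma_j$.

For $j<l\le t$, we have $F_l=H\circ F_j$, where $H$ is the limit of the rescaled map $f^{l-j}$. This limit exists on $F_j(\C)$, and hence on $\C$ by the maximum principle. In particular, $f^{l-j}$ maps $\mathcal N_j$ into $\mathcal N_l$. The map $H$ is affine exactly when $G_j=G_l$.

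For $l=j+1$, the map $H$ is a polynomial of degree at most $d$. It is non-affine exactly when $\mathcal N_j$ contains a critical point of $f$. In this case we call $j$ a \emph{passage}.

\begin{lem}\label{lem:passages}
The passages before $t$ include a sequence $j_1>j_2>\cdots$ such that $G_{j_1+1}=G_t$ and $G_{j_{l+1}+1}=G_{j_l}$ for all $l$. All these groups are infinite. If $G_j$ is infinite, then $[j,t)$ contains only finitely many passages. In this case, the polynomial $H$ with $F_{j+1}=H\circ F_j$ has all its critical points on the core of $F_j$, and maps this core into that of $F_{j+1}$.
\end{lem}
\begin{proof}
Choose a regular point $x$ of $F_t$, and generators $T_1,T_2$ of $G_t$. There are points $x_i\to T_i(x)$ with $\phi_t(x_i)=\phi_t(x)$. They are unique, because $F_t$ is locally injective at $T_i(x)$. Let $j_1+1$ be the first time $j$ at which $\phi_j(x_1)=\phi_j(x_2)=\phi_j(x)$. Then $G_{j_1+1}=G_t$, while $G_{j_1}\ne G_t$ by Hurwitz's theorem and uniqueness.

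The index of $G_{j_1}$ in $G_t$ lies between $2$ and $d$. So $G_{j_1}$ is infinite, and we can repeat the argument. An infinite subgroup of $G_t$ has finite index, so it contains $G_{j_l}$ properly for large $l$. This gives the finiteness claim.

Finally, a cosine is not an entire function of an exponential. So, up to affine maps, $H$ is a power map between two exponentials or a Chebyshev polynomial between two cosines. The statement about cores follows.
\end{proof}

Suppose that $r=s(t)$ and that $\phi_t$ has an entire limit $F_t$. Then $F_t$ has valency at most two on $B(0,1)$, and at least three on $\overline{B(0,2)}$. So $G_t$ is infinite, and the primitive period of $F_t$ has modulus between $1$ and $4$. Since $|F_t|\le1$ on $B(0,1/2)$, there is a universal constant $K_0\geq 2$ such that
\begin{equation}\label{eq:core}
 \text{the core of $F_t$ lies in }B(0,K_0-1).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
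By Lemma~\ref{lem:unbounded}, we can choose $k\to\infty$ such that $T=T(k)\to\infty$ and $T(j)\le T$ for all $j\le k$. Then, for every $t<k+T$ and $m\ge1$,
\begin{equation}\label{eq:record}
 \text{$f^{t-(m+1)T}$ has valency at most two on }B(z,2^ms(t)).
\end{equation}

Apply Proposition~\ref{prop:limit} with $r=s(k)/2$ to the second half of the interval $[k,k+T)$. Its hypotheses hold by the definition of $T$, by \eqref{eq:record} and by Lemma~\ref{lem:mult}. We obtain an entire limit at some time $t_1\ge k+T/2-1$. Hence $F_k$ is entire too, and its group is infinite.

By Lemma~\ref{lem:passages}, $[k,t_1)$ contains an interval $[t_0,t_0+\Theta)$ without passages, where $\Theta\asymp T$. The limit of $f^\Theta$ on $\mathcal N_{t_0}$ is affine. So the following property holds for $t=t_0$:
\begin{equation}\label{eq:P}
 f^\Theta\text{ is injective on }B(z_t,K_0\sigma(t)).
\end{equation}

From now on, let $t\le t_0$ be the \emph{least} time $t\ge2$ that satisfies \eqref{eq:P}. Since $\Theta\to\infty$ and $z_t\in J(f)$, we have $t\to\infty$. By \eqref{eq:P}, $f^{t+\Theta}$ has valency at most two on $B(z,s(t)/2)$. So Proposition~\ref{prop:limit} applies to the interval $[t,t+\Theta)$, again by \eqref{eq:record} and Lemma~\ref{lem:mult}. It follows that, for $r=s(t)$, the map $\phi_t$ tends to a model $F_t$. Its group is infinite, and \eqref{eq:core} holds.

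Among the passages $j_1,\dots,j_d$, there are two, say $a<b$, such that $\mathcal N_a$ and $\mathcal N_b$ contain the same critical point $c$. Put $p=b-a$. If $\sigma_b\ll\sigma_a$, then $f^p$ would map a disc about $c$ containing $z_a$ into itself. This is impossible, as $z_a\in J(f)$. So $\mathcal N_a\subset\mathcal N_b$. Applying $f^{j-a}$, we get
\[
 \mathcal N_j\subset\mathcal N_{j+p}\qquad\text{for }a\le j\le t-p .
\]

Put $t'=t-p>a$. If $j\in[a,t')$ is a passage, then so is $j+p$. Hence the last passage before $t$ lies in $[t',t)$. Let $t'+u$ be the first passage in this interval. We claim that $u\ge\Theta$.

The limit of $f^u$ on $\mathcal N_{t'}$ is affine, so there is $y\in\mathcal N_{t'}$ such that $f^u(y)$ is a critical point. We show that $(y-z_t)/\sigma_t$ tends to a point of the core of $F_t$. There are two cases.

Suppose first that $\sigma_{t'}\ll\sigma_t$. The point $f^{t'-a}(c)=f^{t-b}(c)$ belongs to $\mathcal N_{t'}$, so its distance from $y$ is $o(\sigma_t)$. By Lemma~\ref{lem:passages}, applied from time $b$ to time $t$, this point tends to the core of $F_t$ after rescaling.

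Otherwise $\mathcal N_{t'}=\mathcal N_t$. Then $f^u$ has an affine limit on $\mathcal N_t$, and $f^{u+1}$ has a polynomial limit there. So $\phi_{t+u}$ and $\phi_{t+u+1}$ tend to models with infinite groups. By Lemma~\ref{lem:passages}, the critical point $f^u(y)$ tends to the core of $F_{t+u}$. This core is the image of the core of $F_t$ under the affine limit of $f^u$.

In both cases, $y\in B(z_t,K_0\sigma(t))$ by \eqref{eq:core}. As $y$ is a critical point of $f^{u+1}$, property \eqref{eq:P} gives $u\ge\Theta$, as claimed.

So there is no passage in $[t',t'+\Theta)$, and $f^\Theta$ has an affine limit on $\mathcal N_{t'}$. Since $G_{t'}$ is infinite, we have $s(t')\asymp r$ and $\sigma(t')\asymp\sigma_{t'}$. Hence $t'$ satisfies \eqref{eq:P}. This contradicts the minimality of $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
We recall the standard argument of McMullen and Sullivan \cite[Sections~6, 7 and~9]{MS98}. There is an open and dense set of polynomials $f$ of degree $d$ such that all nearby polynomials are quasiconformally conjugate to $f$. The Teichm\"uller space of such a map has dimension at least $d-1$.

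For any rational map, this dimension equals $n_{AC}+n_{HR}+n_{LF}-n_P$. Here $n_{AC}$ counts certain equivalence classes of critical points with infinite orbit in the Fatou set. The numbers $n_{HR}$, $n_{LF}$ and $n_P$ count cycles of Herman rings, ergodic invariant line fields on the Julia set, and parabolic cycles.

For a polynomial, $n_{HR}=0$, and $n_{LF}=0$ by Theorem~\ref{thm:main}. So all $d-1$ finite critical points of $f$ lie in the Fatou set, and there are no parabolic cycles. The critical orbits then stay away from $J(f)$, so there are no Siegel discs either. Hence $f$ is hyperbolic.

Finally, if $c$ lies in a non-hyperbolic component of the interior of the Mandelbrot set, then $z^2+c$ has an invariant line field on its Julia set \cite[Chapter~4]{McM94}. By Theorem~\ref{thm:main}, there is no such component.
\end{proof}

\end{document}
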